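\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\n}{\nabla}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Symmetrization with respect to quermassintegrals without convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Aleksandrov--Fenchel inequalities between quermassintegrals, defined as mean volumes of projections, hold for every compact set in $\R^n$ and for every positive moment of these volumes. They follow from a theorem of Kruskal--Katona type: among families of affine subspaces of given measure, the family of those meeting a ball is contained in the fewest subspaces of the next dimension. The equality cases are determined. We then extend the symmetrization of Talenti and Tso to functions and domains with no convexity property, and obtain a P\'olya--Szeg\H o principle, a comparison theorem and sharp Sobolev inequalities. In the anisotropic setting the inequalities can fail by any factor, for smooth Wulff shapes arbitrarily close to the ball.

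\medskip
\noindent{\bf MSC 2020:} 52A39, 52A22, 35A23, 35J60.\\
{\bf Keywords:} Symmetrization, Quermassintegrals, Projections, Aleksandrov--Fenchel inequalities, P\'olya--Szeg\H o principle.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Schwarz symmetrization can be applied to any function, because volume is defined for any set and the isoperimetric inequality needs no hypothesis on shape. Its higher order analogues are much more restrictive. Talenti \cite{Ta} and Tso \cite{Tso} replaced the sublevel sets of a convex function by balls with the same quermassintegral, and proved that the Hessian integral
\[
I_k[u]=\int_\Om(-u)S_k(\n^2u)\,dx
\]
does not increase. Della Pietra, Gavitone and Xia \cite{DGX} carried this over to the mixed volumes with a Wulff shape and to quasi-convex functions. As they explain in \cite[Section 3.2]{DGX}, convexity of the sublevel sets is needed in order to apply the Aleksandrov--Fenchel inequalities. The purpose of this paper is to remove that need.

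Quermassintegrals can be extended beyond convex bodies in two classical ways. The first uses curvature integrals of the boundary and requires a sign condition on the curvature. It was pursued by Trudinger \cite{Tr1,Tr2}, Guan and Li \cite{GL}, Chang and Wang \cite{CW} and, recently in $\R^3$, by Li and Li \cite{LL}. The second uses Kubota's formula, see \cite{BZ,Sch}. It applies to every compact set and is monotone under inclusion, as a symmetrization requires. We follow the second way.

Let $G(n,j)$ be the Grassmannian of $j$-dimensional subspaces with its invariant probability measure, $P_E$ the orthogonal projection onto $E$, and $\om_j$ the volume of the unit ball of $\R^j$. For a compact or bounded open set $A\subset\R^n$ and $0<\alpha<\infty$ put
\[
r_{j,\alpha}(A)=\left(\int_{G(n,j)}\Big(\frac{|P_EA|}{\om_j}\Big)^{\alpha}dE\right)^{\frac1{j\alpha}},\qquad r_j(A)=r_{j,1}(A).
\]
For a convex body $r_j$ is the mean radius $(W_{n-j}/\om_n)^{1/j}$, and Aleksandrov's inequalities \cite{Al} state that $r_1\ge r_2\ge\dots\ge r_n$. We show that convexity plays no role in them.

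\begin{thm}\label{thm-sets}
Let $A\subset\R^n$ be compact, $1\le i<j\le n$ and $0<\alpha<\infty$. Then
\begin{equation}\label{AF}
r_{i,\alpha}(A)\ge r_{j,\alpha}(A).
\end{equation}
If $r_{j,\alpha}(A)>0$, equality holds if and only if there is a ball $B$ such that $P_EA$ and $P_EB$ agree up to a null set for almost every $E\in G(n,i)$ and almost every $E\in G(n,j)$.
\end{thm}

For non-convex sets, the sharp comparison of the mean shadow area with the volume was obtained only recently, by Karasev, Petrunin and Plakhov \cite{KPP}. Theorem \ref{thm-sets} compares any two quermassintegrals, and the consecutive pairs are the ones that symmetrization needs. For convex bodies, \eqref{AF} was known for $\alpha=1$, and Milman and Yehudayoff \cite{MY} proved it for $-j\le\alpha\le0$. To our knowledge the case $j<n$, $\alpha>0$, $\alpha\ne1$ is new even for convex bodies.

In fact the projections need not come from a set. Let $\cA$ be a compact family of $(n-j)$-dimensional affine subspaces (flats), and let $\cA^+$ be the family of all $(n-j+1)$-flats that contain a member of $\cA$. Put
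\[
\cA_E=\{y\in E: y+E^\perp\in\cA\},\qquad
r_\alpha(\cA)=\left(\int_{G(n,j)}\Big(\frac{|\cA_E|}{\om_j}\Big)^{\alpha}dE\right)^{\frac1{j\alpha}},
\]
and define $r_\alpha(\cA^+)$ in the same way with $j-1$ in place of $j$. Up to a constant, $r_1(\cA)^j$ is the motion invariant measure of $\cA$. Our main result is the following continuous analogue of the Kruskal--Katona theorem.

\begin{thm}\label{thm-flats}
Let $2\le j\le n$ and $0<\alpha<\infty$. Every compact family $\cA$ of $(n-j)$-flats satisfies
\[
r_\alpha(\cA^+)\ge r_\alpha(\cA).
\]
If $r_\alpha(\cA)>0$, equality holds if and only if there is a ball $B$ such that $\cA$ and $\cA^+$ agree, up to null sets, with the families of flats of the respective dimensions that meet $B$.
\end{thm}

Theorem \ref{thm-sets} allows us to symmetrize any function. Let $\Om$ be an arbitrary bounded open set, and let $u\in C^2(\Om)\cap C(\bar\Om)$ be nonpositive and vanish on $\partial\Om$. We define $u^*_{k-1}$ as the radial function whose sublevel sets have the same $r_{n-k+1}$ as those of $u$. For a symmetric bilinear form $B$, the function $S_l(B)$ is a multiple of the mean of $\det(B|_L)$ over the $l$-dimensional subspaces $L$. We write $S_l^+(B)$ for the same expression in which only the subspaces with $B|_L\ge0$ contribute. Let $h$ be the second fundamental form of the level sets of $u$. We prove in Theorem \ref{pol} that
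\begin{equation}\label{PSintro}
\int_{\{\n u\neq0\}} S^+_{k-1}(h)\,|\n u|^p\,dx\ \ge\ I_{k,p}[u^*_{k-1}],\qquad 1\le k\le n,\quad p\ge1,
\end{equation}
where $I_{k,p}$ is the Hessian energy $\int S_{k-1}(h)|\n u|^p$. If $u$ is quasi-convex, then $S^+_{k-1}(h)=S_{k-1}(h)$, and \eqref{PSintro} is the Euclidean P\'olya--Szeg\H o principle of \cite{Ta,Tso,DGX}. The comparison theorem of Talenti and Tso and the sharp Sobolev inequalities extend to all functions as well.

It is natural to ask for the anisotropic version, in the spirit of \cite{DGX}. When the Wulff shape of a norm $F$ is a zonoid, its mixed volumes are again averages of projections, so that mean radii $r_j^F$ are defined for all compact sets (Section \ref{sec-aniso}). Here the answer is negative.

\begin{thm}\label{thm-counter}
Let $1\le i<j\le n-1$ and $\Lambda>0$. There are a smooth strongly convex norm $F$ whose Wulff shape is a zonoid, as close as we wish to the unit ball in the Hausdorff distance, and a finite union $A$ of convex polytopes, such that $r_j^F(A)>\Lambda\, r_i^F(A)$.
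\end{thm}

The proof of Theorem \ref{thm-flats} has two ingredients. The first is a sharp bound for the volume of a compact set by the geometric mean of its hyperplane shadows. For convex bodies this is the averaged Loomis--Whitney inequality of \cite{MY}, and weighted averages of shadows of convex bodies were studied by Ball \cite{Ball}. We use mass transport, following Gromov's proof of the isoperimetric inequality \cite{MS} and Barthe's proof of the Brascamp--Lieb inequality \cite{Bar}. We apply it to an anisotropic Hessian matrix of the type considered in \cite{DGX}, chosen so that each line pays at most once, however often it crosses the set.

The second ingredient allows us to average this bound over $G(n,j)$. A direct average fails, because Jensen's inequality goes the wrong way. We generate the subspaces by independent Gaussian vectors and apply Finner's inequality \cite{Fin}, which gives the right exponent with constant one.

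We stress that all our statements concern projections and the operators $S_k^+$. We do not settle the Aleksandrov--Fenchel inequalities for the signed curvature integrals of general $k$-convex domains.

The paper is arranged as follows. Section 2 contains the inequality for hyperplane shadows. Theorems \ref{thm-sets}--\ref{thm-counter} are proved in Section 3. Section 4 defines the symmetrization and proves the P\'olya--Szeg\H o principle. The applications are in Section 5.

\section{Shadows and an anisotropic Hessian matrix}

\subsection{Preliminaries}\

Integrals over spheres and Grassmannians are taken with respect to the invariant probability measures. We write $G(V,l)$ for the Grassmannian of a subspace $V$, and set $\om_0=1$. We recall that
\begin{equation}\label{bd}
b_d:=\int_{S^{d-1}}|v_1|\,dv=\frac{2\om_{d-1}}{d\,\om_d}.
\end{equation}
For a compact family $\cA$ of flats, the family $\cA^+$ is compact, the sets $\cA_E$ are compact, and $E\mapsto|\cA_E|$ is bounded and upper semicontinuous. The same therefore holds for the volumes of the projections of a compact set. We shall use three known results.

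\smallskip
(a) {\it Mass transport} \cite{Br,Mc1}, \cite[Theorem 4.4]{Mc2}. Let $f_0,f_1$ be probability densities on $\R^d$. There is a convex function $u:\R^d\to(-\infty,+\infty]$ whose gradient pushes $f_0\,dx$ forward to $f_1\,dx$. At $f_0\,dx$-almost every point, $u$ is twice differentiable in the sense of Aleksandrov and $f_1(\n u)\det\n^2u=f_0$.

\smallskip
(b) {\it Finner's inequality} \cite{Fin}. Let $g_1,\dots,g_j$ be independent, $j\ge2$, and let $X_l\ge0$ be a function of the $g_m$ with $m\ne l$. Then
\[
\EE\prod_{l=1}^jX_l^{\frac1{j-1}}\le\prod_{l=1}^j(\EE X_l)^{\frac1{j-1}}.
\]

(c) {\it Volume of a zonoid} \cite[Section 5.3]{Sch}. The convex body in $\R^d$ with support function $\int|\xi\cdot v|\,d\mu(v)$ has volume
\[
\frac{2^d}{d!}\int|\det(v_1,\dots,v_d)|\,d\mu(v_1)\cdots d\mu(v_d).
\]

\subsection{Weighted shadows}\

In the rest of this section $d\ge2$, the set $A\subset\R^d$ is compact with $|A|>0$, and $s(v)=|P_{v^\perp}A|$. The function $s$ is bounded, and $s\ge|A|/\operatorname{diam}A>0$.

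\begin{prop}\label{prop-weight}
Let $w$ be a Borel function on $S^{d-1}$ lying between two positive constants. Let $Z_w$ be the zonoid with support function $h_w(\xi)=\int|\xi\cdot v|\,w(v)\,dv$. Then
\begin{equation}\label{weight}
d\,|Z_w|^{\frac1d}|A|^{\frac{d-1}d}\le2\int_{S^{d-1}}s(v)w(v)\,dv.
\end{equation}
If equality holds, then $A$ is homothetic to $Z_w$ up to a null set.
\end{prop}

\begin{proof}
Consider the smooth function
\[
\Phi(\xi)=\int\log\cosh(\xi\cdot v)\,w(v)\,dv,\qquad
\n^2\Phi(\xi)=\int\sech^2(\xi\cdot v)\,v\otimes v\,w(v)\,dv>0.
\]
Since $|\tanh|<1$, we have $\n\Phi(\xi)\cdot\eta<h_w(\eta)$ for all $\eta\ne0$, so $\n\Phi$ takes its values in the interior of $Z_w$. Since $\Phi\ge h_w-C$, the function $\Phi(\xi)-y\cdot\xi$ attains a minimum for each $y$ in that interior. Thus $\n\Phi$ is a diffeomorphism of $\R^d$ onto the interior of $Z_w$, and $\int\det\n^2\Phi=|Z_w|$.

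Apply (a) with $f_0=\mathbf 1_A/|A|$ and $f_1=\det\n^2\Phi/|Z_w|$. Let $D$ be the interior of $\{u<\infty\}$. It is convex, and $|A\setminus D|=0$. The anisotropic Hessian matrix
\[
N=\n^2\Phi(\n u)\,\n^2u
\]
is similar to a positive semidefinite matrix. Almost everywhere in $A$ it satisfies $\det N=\lambda^d$, where $\lambda=(|Z_w|/|A|)^{1/d}$. By the inequality of arithmetic and geometric means,
\begin{equation}\label{amgm}
d\lambda|A|\le\int_A\tr N\,dx=\int_{S^{d-1}}\left(\int_A\sech^2(v\cdot\n u)\,\n^2u(v,v)\,dx\right)w(v)\,dv.
\end{equation}

Fix $v$. For $y\in v^\perp$, let $\varphi_y(t)=u(y+tv)$ on the interval where $y+tv\in D$, and let $\psi_y=\tanh\varphi_y'$, using the right derivative. The function $\psi_y$ is nondecreasing and takes its values in $(-1,1)$. Where $u$ is twice differentiable, $\psi_y'=\sech^2(v\cdot\n u)\n^2u(v,v)$. For almost every $y$ we therefore have
\begin{equation}\label{line}
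\int_{\{t:\,y+tv\in A\}}\psi_y'(t)\,dt\le2,
\end{equation}
and the integral vanishes unless $y\in P_{v^\perp}A$. By Fubini's theorem, the inner integral in \eqref{amgm} is at most $2s(v)$. This proves \eqref{weight}.

Now assume equality. Then $N=\lambda I$ almost everywhere in $A$. Moreover, for almost every $v$, equality holds in \eqref{line} for almost every $y\in P_{v^\perp}A$. For such $y$ the whole increment of $\psi_y$ comes from its absolutely continuous part on $A$. Hence the measure $\varphi_y''$ equals $\mathbf 1_A\n^2u(v,v)\,dt$.

Subtract $\mathbf 1_A\n^2u\,dx$ from the distributional Hessian of $u$ in $D$. The remainder is a positive semidefinite matrix measure, which we write as $\Theta\,d\nu$ with $\tr\Theta=1$. The $(v,v)$ entry of the distributional Hessian is the integral of the measures $\varphi_y''$ over $y\in v^\perp$. Consequently $\Theta(v,v)\,d\nu$ vanishes on the cylinder $A+\R v$ for almost every $v$, and
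\[
\int_D\int_{\{v:\,x\in A+\R v\}}\Theta(x)(v,v)\,dv\,d\nu(x)=0.
\]
For each $x$ the inner domain has positive measure, because $|A|>0$. Also $\Theta(x)(v,v)>0$ outside a proper subspace. Hence $\nu=0$.

It follows that $T=\n\Phi(\n u)$ belongs to $W^{1,1}_{\rm loc}(D)$ and that $\n T=\lambda\mathbf 1_AI$. Given $a$, choose $b\ne a$. Then $\lambda\,\partial_a\mathbf 1_A=\partial_b\partial_aT^b=0$ in $D$. So $A=D$ up to a null set, and $T(x)=\lambda(x-x_0)$. As $T$ pushes the uniform measure on $A$ to the uniform measure on $Z_w$, the last assertion follows.
\end{proof}

\subsection{The geometric mean of the shadows}\

\begin{cor}\label{cor-log}
We have
\begin{equation}\label{logLW}
\Big(\frac{|A|}{\om_d}\Big)^{\frac{d-1}d}\le\exp\int_{S^{d-1}}\log\frac{s(v)}{\om_{d-1}}\,dv.
\end{equation}
If equality holds, then $A$ is a ball up to a null set.
\end{cor}

\begin{proof}
The probability measure on $(S^{d-1})^d$ with density proportional to $|\det(v_1,\dots,v_d)|$ has uniform marginals. For $w\equiv1$ the zonoid is the ball of radius $b_d$. So (c) and Jensen's inequality give
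\[
|Z_w|\ge b_d^d\,\om_d\exp\Big(d\int\log w\,dv\Big).
\]
Equality holds here only if $w(v_1)\cdots w(v_d)$ is almost everywhere constant, that is, only if $w$ is. Take $w=\om_{d-1}/s$. The right side of \eqref{weight} is then $2\om_{d-1}=d\,b_d\om_d$, and \eqref{logLW} follows. In the case of equality $w$ is constant almost everywhere, so $Z_w$ is a ball. By Proposition \ref{prop-weight}, so is $A$ up to a null set.
\end{proof}

\section{Aleksandrov--Fenchel inequalities for arbitrary sets}

\subsection{An inequality on Grassmannians}\

Fix $2\le j\le n$. Let $g_1,\dots,g_j$ be independent standard Gaussian vectors in $\R^n$, and put
\[
\mathbf E=\spn(g_1,\dots,g_j),\qquad \mathbf H_l=\spn(g_m:m\ne l).
\]
By rotation invariance, $\mathbf E$ is uniform in $G(n,j)$. Given $\mathbf E$, each $\mathbf H_l$ is uniform in $G(\mathbf E,j-1)$.

Given $\mathbf E$, the coordinates of $(g_1,\dots,g_j)$ in an orthonormal basis of $\mathbf E$ form a matrix $X$ with density proportional to $|\det X|^{n-j}e^{-|X|^2/2}$. The normals of the $\mathbf H_l$ in $\mathbf E$ are the directions of the dual basis. So the conditional law of $(\mathbf H_1,\dots,\mathbf H_j)$ has the same null sets as the product of the uniform measures.

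We also use the following remark.
\begin{quote}
$(*)$ Suppose that for each $l$ in an index set $J$, an integrable random variable $Y$ agrees almost surely with a function that does not involve $g_l$. Then $Y$ agrees almost surely with a function of the $g_m$, $m\notin J$.
\end{quote}
Indeed, integration in $g_l$ leaves $Y$ unchanged for each $l\in J$.

For a bounded Borel function $f\ge0$ on $G(n,j-1)$, define
\[
\mathcal Gf(E)=\exp\int_{G(E,j-1)}\log f(H)\,dH,\qquad E\in G(n,j),
\]
with $\exp(-\infty)=0$.

\begin{prop}\label{prop-grass}
We have
\[
\int_{G(n,j)}(\mathcal Gf)^{\frac j{j-1}}\,dE\le\Big(\int_{G(n,j-1)}f\,dH\Big)^{\frac j{j-1}},
\]
with equality only if $f$ is constant almost everywhere.
\end{prop}

\begin{proof}
Let $Y=\prod_{l=1}^jf(\mathbf H_l)^{1/(j-1)}$. By Jensen's inequality,
\begin{equation}\label{jensen}
\mathcal Gf(\mathbf E)^{\frac j{j-1}}=\exp\EE[\log Y\mid\mathbf E]\le\EE[Y\mid\mathbf E].
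\end{equation}
The factor $f(\mathbf H_l)$ does not involve $g_l$, and its expectation is $\int f$. So (b) gives $\EE Y\le(\int f)^{j/(j-1)}$, which proves the inequality.

Suppose equality holds. Then equality holds almost surely in \eqref{jensen}, so $Y$ is constant given $\mathbf E$. Thus, for almost every $E$, the product $f(H_1)\cdots f(H_j)$ is constant almost everywhere on $G(E,j-1)^j$. Whether this constant is zero or positive, $f$ must be constant almost everywhere on $G(E,j-1)$. Hence $f(\mathbf H_1)=f(\mathbf H_l)$ almost surely for every $l$. By $(*)$, $f(\mathbf H_1)$ is constant.
\end{proof}

\subsection{Proofs of the main inequalities}\

\begin{proof}[Proof of Theorem \ref{thm-flats}]
Put
\[
a(E)=|\cA_E|/\om_j,\qquad f(H)=|\cA^+_H|/\om_{j-1}.
\]
Let $H\subset E$ be a hyperplane of $E$ and $y\in\cA_E$. The flat $P_Hy+H^\perp$ contains $y+E^\perp$. Therefore
\begin{equation}\label{incl}
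P_H\cA_E\subset\cA_H^+.
\end{equation}
Corollary \ref{cor-log}, applied in $E$, gives
\begin{equation}\label{point}
a(E)^\alpha\le\big(\mathcal G(f^\alpha)(E)\big)^{\frac j{j-1}}.
\end{equation}
This is trivial if $a(E)=0$. We integrate and apply Proposition \ref{prop-grass} to $f^\alpha$, and obtain
\[
r_\alpha(\cA)^{j\alpha}\le\Big(\int f^\alpha\Big)^{\frac j{j-1}}=r_\alpha(\cA^+)^{j\alpha}.
\]

Assume now that $r_\alpha(\cA)=r_\alpha(\cA^+)=r>0$. By Proposition \ref{prop-grass}, $f=r^{j-1}$ almost everywhere, and equality holds in \eqref{point} for almost every $E$. For such $E$, Corollary \ref{cor-log} shows that $\cA_E$ is, up to a null set, a ball $B_E\subset E$ of radius $r$. Let $c(E)$ be its centre. Since $\cA_E$ is compact, it contains $B_E$.

By \eqref{incl}, $\cA^+_H$ contains $P_HB_E$, and for almost every pair $H\subset E$ these two sets have the same volume. So the barycentre $b(H)$ of $\cA_H^+$ equals $P_Hc(E)$ for almost every such pair.

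It remains to show that the centres are the projections of a single point. For $l\ge2$ we have $g_1\in\mathbf H_l$, so that
\[
c(\mathbf E)\cdot g_1=b(\mathbf H_l)\cdot g_1\quad\text{almost surely}.
\]
By $(*)$, $c(\mathbf E)\cdot g_1=\gamma(g_1)$ for a function $\gamma$ with $|\gamma(x)|\le C|x|$. An orthogonal transformation of the $j$-tuple $(g_1,\dots,g_j)$ preserves its law and its span. So the same identity holds with $g_2$, or with $g=(g_1+g_2)/\sqrt2$, in place of $g_1$. Hence
\[
\gamma(g)=\frac{\gamma(g_1)+\gamma(g_2)}{\sqrt2}\quad\text{almost surely}.
\]
Take the conditional expectation given $g$. On the right side, the Hermite component of $\gamma$ of degree $m$ is multiplied by $2^{(1-m)/2}$. Only $m=1$ is possible, so $\gamma(x)=c\cdot x$ for some $c\in\R^n$.

Given $\mathbf E$, the vector $g_1$ has a density in $\mathbf E$. Therefore $c(E)=P_Ec$ for almost every $E$. The ball $B$ with centre $c$ and radius $r$ has the required property. The converse is clear.
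\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-sets}]
Let $\cA$ be the family of $(n-j)$-flats that meet $A$. Then $\cA_E=P_EA$, and $\cA^+$ is the family of $(n-j+1)$-flats that meet $A$. Theorem \ref{thm-flats} gives $r_{j-1,\alpha}(A)\ge r_{j,\alpha}(A)$, and \eqref{AF} follows by iteration.

If equality holds in \eqref{AF} with a positive value $r$, then it holds for the pair $(j-1,j)$. So there is a ball $B$ of radius $r$ such that $P_EA=P_EB$ up to a null set for almost every $E\in G(n,j)$. By compactness $P_EB\subset P_EA$ for these $E$. Projecting once more, the same inclusion holds for almost every $E\in G(n,i)$. As $r_{i,\alpha}(A)=r$, the two projections have the same volume for almost every such $E$. The converse is clear.
\end{proof}

\begin{rem}\label{rem-open}
A bounded open set is an increasing union of compact sets. By monotone convergence, \eqref{AF} holds for bounded open sets too.
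\end{rem}

\begin{rem}
The equality statement has to be made in terms of projections. For instance, a sphere has the same proper projections as the ball that it bounds. Also, the three-term inequalities $r_j^{2j}\ge r_{j-1}^{j-1}r_{j+1}^{j+1}$, valid for convex bodies, do not extend. The union of a ball and a long segment violates the one with $j=2$.
\end{rem}

\subsection{Other Wulff shapes}\label{sec-aniso}\

Let $F(\xi)=\int|\xi\cdot v|\,d\mu(v)$ be a norm, where $\mu$ is a finite positive measure on $S^{n-1}$. Its closed Wulff ball $Z$ is the zonoid with support function $F$. For a compact set $A$ and $k=n-j$ put
\[
M_j^\mu(A)=\int|v_1\wedge\dots\wedge v_k|\;\big|P_{\spn(v_1,\dots,v_k)^\perp}A\big|\,d\mu(v_1)\cdots d\mu(v_k),
\qquad
r^F_j(A)=\Big(\frac{M_j^\mu(A)}{M_j^\mu(Z)}\Big)^{\frac1j}.
\]
If $A$ is convex, then $2^kj!\,M_j^\mu(A)/n!$ is the mixed volume of $j$ copies of $A$ and $k$ copies of $Z$, see \cite[Section 5.3]{Sch}. So $r_j^F$ is the anisotropic mean radius $\zeta_{k,F}$ of \cite{DGX}, and $r_i^F\ge r_j^F$ on convex bodies for $i<j$. When $F$ is the Euclidean norm, $r_j^F=r_j$.

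The example below is a finite version of the sets with prescribed projections of Falconer \cite{Fal}.

\begin{proof}[Proof of Theorem \ref{thm-counter}]
Let $k=n-j\ge1$. In this proof $c$ and $C$ denote positive constants that depend only on $n$. For large $N$, choose unit vectors $v_1,\dots,v_N$ with the following properties: $v_a=e_a$ for $a\le k$; any $n$ of them are linearly independent; and the measures $\frac1N\sum\delta_{v_a}$ converge weakly to the uniform measure as $N\to\infty$. Let $\mu=\frac1{Nb_n}\sum\delta_{v_a}$. Then $Z$ converges to the unit ball, so $M_i^\mu(Z)$ and $M_j^\mu(Z)$ lie between $c$ and $C$.

Let $T_1,\dots,T_M$ be the subsets of $\{1,\dots,N\}$ that have $n-i$ elements and do not contain $\{1,\dots,k\}$. For each $l$ choose $a_l\le k$ with $a_l\notin T_l$. By linear independence, there is a unit vector $\xi_l$ that is orthogonal to every $v_a$ with $a\in T_l$ and satisfies $\xi_l\cdot e_{a_l}\ne0$. Put $\delta=N^{-k}$ and $\eta_0=1/2$, and define recursively
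\[
\varepsilon_l=\eta_{l-1}|\xi_l\cdot e_{a_l}|,\qquad \eta_l=\delta\varepsilon_l/2,\qquad Y_l=\varepsilon_l\mathbb Z+[-\eta_l,\eta_l].
\]
The set
\[
A=\{x\in[0,1]^n:\ \xi_l\cdot x\in Y_l\ \text{ for }l=1,\dots,M\}
\]
is a finite union of convex polytopes.

Write $x=(z,y)\in\R^k\times\R^j$ and fix $y\in[0,1]^j$. We claim that the points $z\in[0,1]^k$ satisfying the first $l$ constraints include a ball of radius $\eta_l$. This is clear for $l=0$. Given such a ball for $l-1$, move its centre in the direction $\pm e_{a_l}$, by at most $\eta_{l-1}/2$, until $\xi_l\cdot x\in\varepsilon_l\mathbb Z$. The ball of radius $\eta_l\le\eta_{l-1}/2$ about the new point proves the claim. Hence $A$ projects onto $[0,1]^j$, and
\[
M_j^\mu(A)\ge cN^{-k}.
\]

On the other hand, the projection of $A$ along $\spn(v_a:a\in T_l)$ lies in a ball of radius $\sqrt n$ and in the set $\{\xi_l\cdot x\in Y_l\}$. So its volume is at most $C\delta$. The remaining $(n-i)$-tuples of distinct indices contain $1,\dots,k$. There are at most $CN^{j-i}$ of them, and each has mass at most $CN^{-(n-i)}$. Thus
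\[
M_i^\mu(A)\le C\delta+CN^{-k}\le CN^{-k}.
\]
For large $N$ it follows that
\[
r_j^F(A)\ge cN^{k(\frac1i-\frac1j)}\,r_i^F(A),
\]
and the factor on the right exceeds $\Lambda$.

Finally, fix $N$. Since $A$ is a finite union of compact convex sets, the integrands that define $M_i^\mu(A)$ and $M_j^\mu(A)$ are continuous. So the strict inequality persists when $\mu$ is replaced by a weakly close measure with a smooth positive density. The corresponding norm is smooth and strongly convex.
\end{proof}

\section{Symmetrization of arbitrary functions}

\subsection{The symmetrand}\

From now on $\Om\subset\R^n$ is any bounded open set, $1\le k\le n$, and
\[
j=n-k+1.
\]
Let $\Phi(\Om)$ be the class of functions $u\in C^2(\Om)\cap C(\bar\Om)$ with $u\le0$, $u\not\equiv0$ and $u=0$ on $\partial\Om$. We extend them by zero to $\R^n$. Put
\[
m=\min u,\qquad \Om_t=\{u<t\},\qquad \zeta(t)=r_j(\Om_t)\quad(t\le0),\qquad R=r_j(\Om).
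\]
The function $\zeta$ is nondecreasing and left continuous. It vanishes for $t\le m$ and is positive on $(m,0]$.

\begin{defn}
Let $\Om^*_{k-1}$ be the ball of radius $R$ about the origin. The $(k-1)$-symmetrand of $u\in\Phi(\Om)$ is
\[
u^*_{k-1}(x)=\rho(|x|),\qquad \rho(r)=\sup\{t\le0:\zeta(t)\le r\},\quad 0\le r\le R.
\]
\end{defn}

For $t\le0$, the set $\{u^*_{k-1}<t\}$ is the open ball of radius $\zeta(t)$. For a quasi-convex function on a convex domain we recover the symmetrand of \cite{Ta,Tso,DGX}.

\begin{prop}\label{prop-norms}
We have $|\Om_t|\le\om_n\zeta(t)^n$. Consequently $\|u\|_{L^q(\Om)}\le\|u^*_{k-1}\|_{L^q(\Om^*_{k-1})}$ for $1\le q\le\infty$.
\end{prop}

\begin{proof}
The first assertion is $r_n(\Om_t)\le r_j(\Om_t)$, see Remark \ref{rem-open}. The second follows by integrating over the levels.
\end{proof}

\subsection{Hessian energies and projections}\

For a symmetric bilinear form $B$ on a $d$-dimensional Euclidean space $V$, let $\det_+B=\det B$ if $B\ge0$, and $\det_+B=0$ otherwise. Define $S_0^+=1$ and
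\[
S_l^+(B)=\binom dl\int_{G(V,l)}{\det}_+(B|_L)\,dL.
\]
If $B\ge0$, then $S_l^+(B)=S_l(B)$, as one sees by averaging the sum of the principal minors over all orthonormal bases.

Where $\n u\ne0$, let $h$ be the restriction of $\n^2u/|\n u|$ to $(\n u)^\perp$. For $p\ge1$ put
\[
I^+_{k,p}[u]=\int_{\{\n u\ne0\}}S^+_{k-1}(h)\,|\n u|^p\,dx.
\]
If $u$ is quasi-convex, then $h\ge0$, and $I^+_{k,p}$ is the Euclidean case of the functional $I_{k,p}$ of \cite[Section 4.2]{DGX}. For a radial function $\rho(|x|)$ with $\rho$ nondecreasing and absolutely continuous, this functional is given by
\begin{equation}\label{radial}
I_{k,p}[\rho(|\cdot|)]=n\om_n\binom{n-1}{k-1}\int_0^R\rho'(r)^p\,r^{n-k}\,dr,
\end{equation}
and the Hessian integral is $I_k=\frac1kI_{k,k+1}$.

The projection of $u$ onto a subspace $E$ is
\[
u_E(y)=\min\{u(x):x\in y+E^\perp\},\qquad y\in E.
\]
Such projections were used for quasi-concave functions in \cite{BCF,MR}. We have $\{u_E<t\}=P_E\Om_t$ for $t\le0$. If $t_0<0$, then $\min(u,t_0)$ is Lipschitz on $\R^n$ with constant $K(t_0)=\max_{\{u\le t_0\}}|\n u|$. The same is therefore true of $\min(u_E,t_0)$. Define
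\[
e_p(t)=\int_{G(n,j)}\int_{\{u_E<t\}}|\n u_E|^p\,dy\,dE,\qquad
J_{k,p}[u]=\frac{n\om_n}{j\om_j}\binom{n-1}{k-1}e_p(0).
\]

\begin{prop}\label{prop-kubota}
For every $u\in\Phi(\Om)$ we have $J_{k,p}[u]\le I^+_{k,p}[u]$.
\end{prop}

\begin{proof}
For $k=1$ both sides equal $\int|\n u|^p$. Let $k\ge2$. Consider the $C^1$ manifold of pairs $(x,L)$ with $\n u(x)\ne0$ and $L\in G(\n u(x)^\perp,k-1)$, and the map $(x,L)\mapsto x+L$ into the space of $(k-1)$-flats. Both manifolds have dimension $k(n-k+1)$.

To compute the Jacobian at $(x,L)$, choose an orthonormal basis with $L=\spn(e_1,\dots,e_{k-1})$ and $e_n=\n u/|\n u|$. A nearby subspace is spanned by vectors $e_a+\sum_{b\ge k}z_{ab}e_b$, $a<k$. To first order, it is orthogonal to $\n u(x+\dot x)$ if and only if
\[
z_{an}=-\n^2u(e_a,\dot x)/|\n u|.
\]
So the differential of the map is
\[
\big(\dot x,(z_{ab})_{b<n}\big)\longmapsto\big(P_{L^\perp}\dot x,(z_{ab})_{b<n},(z_{an})\big),
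\]
and its determinant has absolute value $|\det(h|_L)|$. For every Borel function $\phi\ge0$, the area formula gives
\begin{equation}\label{area}
\int_{G(n,j)}\int_E\ \sum_{\substack{x\in y+E^\perp\\ \n u(x)\in E\setminus\{0\}}}\phi(x,E^\perp)\,dy\,dE
=\frac{j\om_j}{n\om_n}\int_{\{\n u\ne0\}}\int_{G(\n u^\perp,k-1)}\phi(x,L)\,|\det(h|_L)|\,dL\,dx.
\end{equation}
The constant depends only on $n$ and $k$. It is found by taking $u=|x|^2/2$ and $\phi=\phi(|x|)$.

Suppose that $u_E(y)<0$ and that $u_E$ is differentiable at $y$. Let $x$ be a minimum point of $u$ on $y+E^\perp$. Then $\n u(x)\in E$ and $\n^2u(x)|_{E^\perp}\ge0$. Also $u_E(y+z)\le u(x+z)$ for $z\in E$, with equality at $z=0$, so $\n u(x)=\n u_E(y)$. Take $\phi(x,L)=|\n u(x)|^p$ if $h|_L\ge0$, and $\phi=0$ otherwise. The left side of \eqref{area} is then at least $e_p(0)$, and the assertion follows.
\end{proof}

\subsection{P\'olya--Szeg\H o type inequalities}\

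\begin{prop}\label{prop-level}
The function $\rho$ is absolutely continuous on $[0,R]$, and $\rho(R)=0$. For almost every $t\in(m,0)$ we have $\zeta'(t)>0$ and
\begin{equation}\label{level}
e_p'(t)\ge j\om_j\,\frac{\zeta(t)^{j-1}}{\zeta'(t)^{p-1}}.
\end{equation}
Moreover,
\begin{equation}\label{change}
\int_m^0\frac{\zeta(t)^{j-1}}{\zeta'(t)^{p-1}}\,dt=\int_0^R\rho'(r)^p\,r^{j-1}\,dr.
\end{equation}
\end{prop}

\begin{proof}
Let $m<s<t\le t_0<0$. Fix $E\in G(n,j)$ and a unit vector $v\in E$, and put $H=E\cap v^\perp$. On the line $y+\R v$, $y\in H$, the function $u_E$ has minimum $u_H(y)$ and vanishes outside a bounded interval. So it takes each value in $(u_H(y),0)$ at least twice. Integrating over $y$ gives
\[
\int_{\{s\le u_E<t\}}|\n u_E\cdot v|\ge2\int_s^t|P_H\Om_\tau|\,d\tau.
\]
We average over $v$ and $E$, use \eqref{bd}, and apply Theorem \ref{thm-sets} to $\Om_\tau$ through Remark \ref{rem-open}. This yields
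\begin{equation}\label{e1}
e_1(t)-e_1(s)\ge j\om_j\int_s^tr_{j-1}(\Om_\tau)^{j-1}\,d\tau\ge j\om_j\int_s^t\zeta(\tau)^{j-1}\,d\tau.
\end{equation}
For $j=1$ both integrands are to be read as $1$.

The mean volume of the sets $\{s\le u_E<t\}$ is $\om_j(\zeta(t)^j-\zeta(s)^j)$. Hence
\begin{align*}
e_1(t)-e_1(s)&\le K(t_0)\,\om_j\big(\zeta(t)^j-\zeta(s)^j\big),\\
e_1(t)-e_1(s)&\le\big(e_p(t)-e_p(s)\big)^{\frac1p}\Big(\om_j\big(\zeta(t)^j-\zeta(s)^j\big)\Big)^{1-\frac1p},
\end{align*}
the second by H\"older's inequality. All these functions are monotone, so they are differentiable almost everywhere. Combine each estimate with \eqref{e1}, divide by $t-s$ and let $s\to t$. We find $\zeta'\ge1/K(t_0)$ almost everywhere on $(m,t_0)$, and we find \eqref{level}.

It follows that $\zeta(t)-\zeta(s)\ge(t-s)/K(t_0)$ for $m\le s<t\le t_0$. So $\rho$ is continuous and nondecreasing, is locally Lipschitz on $[0,\zeta(0))$, and vanishes on $[\zeta(0),R]$. In particular it is absolutely continuous. Also $\rho(\zeta(t))=t$ on $[m,0]$.

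If $\rho'(r)$ exists and is positive, then $t=\rho(r)$ satisfies
\begin{equation}\label{inverse}
\zeta(t)=r,\qquad\zeta'(t)=1/\rho'(r).
\end{equation}
The substitution $t=\rho(r)$ now gives \eqref{change}.
\end{proof}

\begin{thm}\label{pol}
Let $\Om\subset\R^n$ be a bounded open set, $u\in\Phi(\Om)$, $1\le k\le n$ and $p\ge1$. Then
\[
I^+_{k,p}[u]\ge J_{k,p}[u]\ge I_{k,p}[u^*_{k-1}].
\]
Both inequalities are equalities when $\Om$ is a ball and $u$ is a nondecreasing function of the distance to its centre.
\end{thm}

\begin{proof}
The first inequality is Proposition \ref{prop-kubota}. Since $e_p$ is nondecreasing, \eqref{level} and \eqref{change} give
\[
e_p(0)\ge\int_m^0e_p'(t)\,dt\ge j\om_j\int_0^R\rho'(r)^p\,r^{j-1}\,dr.
\]
As $j-1=n-k$, the second inequality follows from \eqref{radial}. For a nondecreasing radial function on a ball, all three quantities are given by \eqref{radial}.
\end{proof}

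\section{Applications}

\subsection{A comparison result}\

For quasi-convex functions, the integral of $S_k(\n^2u)$ over a sublevel set is computed by the divergence theorem. The next estimate replaces that computation. Its proof is the classical argument of Aleksandrov with the gradient map, applied on each $k$-flat.

\begin{prop}\label{prop-flux}
Let $u\in\Phi(\Om)$. For almost every $t\in(m,0)$,
\begin{equation}\label{flux}
\int_{\Om_t}S_k^+(\n^2u)\,dx\ge\om_n\binom nk\frac{\zeta(t)^{n-k}}{\zeta'(t)^k}.
\end{equation}
\end{prop}

\begin{proof}
Fix $m<s<t<0$. Choosing $E\in G(n,j)$ and a unit vector $v\in E$ at random is the same as choosing $L=E^\perp\oplus\R v\in G(n,k)$ and a unit vector $v\in L$ at random.

For $y\in L^\perp$, let $U$ be the restriction of $u$ to $y+L$. For $\xi\in L$, let $N(\xi)$ be the number of points of $(y+L)\cap\Om_t$ at which $\n U=\xi$ and $\n^2U\ge0$. The area formula and polar coordinates give
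\begin{equation}\label{count}
\int_{(y+L)\cap\Om_t}{\det}_+\n^2U=\int_LN(\xi)\,d\xi
=\frac{k\om_k}2\int_{S^{n-1}\cap L}\int_\R N(\lambda v)|\lambda|^{k-1}\,d\lambda\,dv.
\end{equation}

Let $w(z)=u_E(y+zv)$ for $z\in\R$. This is the minimum of $U$ on the hyperplane $\{x\cdot v=z\}$ of $y+L$. The function $\min(w,t)$ is Lipschitz. So for almost every $\tau\in(s,t)$, the derivative $w'$ exists and is nonzero at all points of $\{w=\tau\}$. These points are then the endpoints of the components $(a,b)$ of $\{w<\tau\}$, and $w'(a)<0<w'(b)$.

Let $w'(a)<\lambda<w'(b)$. The function $w(z)-\lambda z$ attains its minimum over $[a,b]$ in the interior. Hence $U(x)-\lambda x\cdot v$ has a local minimum at a point of $\Om_\tau$ with $a<x\cdot v<b$. This point is counted by $N(\lambda v)$, and different components give different points. Integrating in $\lambda$, we get
\[
\sum_{w(z)=\tau}|w'(z)|^k\le k\int_\R N(\lambda v)|\lambda|^{k-1}\,d\lambda.
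\]
The one-dimensional coarea formula then gives
\[
\int_{\{s\le w<t\}}|w'|^{k+1}\,dz\le(t-s)\,k\int_\R N(\lambda v)|\lambda|^{k-1}\,d\lambda.
\]

We integrate over $y$, average over $v$ and $L$, and use \eqref{count} together with
\[
\int_{S^{j-1}}|v_1|^{k+1}dv=\frac{\Gamma(\frac j2)\Gamma(\frac k2+1)}{\sqrt\pi\,\Gamma(\frac n2+1)}=\frac{2\om_n}{j\om_j\om_k}.
\]
The result is
\[
\frac{\om_n}{j\om_j}\big(e_{k+1}(t)-e_{k+1}(s)\big)\le(t-s)\binom nk^{-1}\int_{\Om_t}S_k^+(\n^2u)\,dx.
\]
Divide by $t-s$, let $s\to t$, and apply \eqref{level} with $p=k+1$.
\end{proof}

Integrating \eqref{flux} over $(m,0)$ and using \eqref{change} and \eqref{radial}, we obtain a second form of the P\'olya--Szeg\H o principle.

\begin{cor}
For every $u\in\Phi(\Om)$,
\[
\int_\Om(-u)S_k^+(\n^2u)\,dx\ge I_k[u^*_{k-1}].
\]
\end{cor}

\begin{thm}\label{thm-comp}
Let $\Om\subset\R^n$ be a bounded open set and $0\le f\in L^1(\Om)$. Let $f^\sharp$ be the symmetric decreasing rearrangement of $f$, extended by zero. If $u\in\Phi(\Om)$ satisfies
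\[
S_k^+(\n^2u)\le f\quad\text{almost everywhere in }\Om,
\]
then in $\Om^*_{k-1}$ we have
\[
u^*_{k-1}(x)\ge v(x):=-\int_{|x|}^R\left(\frac{r^{k-n}}{\om_n\binom nk}\int_{\{|z|<r\}}f^\sharp\,dz\right)^{\frac1k}dr.
\]
Here $v$ is the radial solution of $S_k(\n^2v)=f^\sharp$ in $\Om^*_{k-1}$ that vanishes on the boundary.
\end{thm}

\begin{proof}
Combine \eqref{flux}, the Hardy--Littlewood inequality and Proposition \ref{prop-norms}. For almost every $t\in(m,0)$ this gives
\[
\om_n\binom nk\frac{\zeta(t)^{n-k}}{\zeta'(t)^k}\le\int_{\Om_t}f\le\int_{\{|z|<\zeta(t)\}}f^\sharp.
\]
Since $\rho$ is absolutely continuous, $\rho'=0$ almost everywhere on the preimage of the exceptional set of levels. So \eqref{inverse} shows that
\[
\om_n\binom nk r^{n-k}\rho'(r)^k\le\int_{\{|z|<r\}}f^\sharp\qquad\text{for almost every }r\in(0,R).
\]
Solve for $\rho'$ and integrate from $|x|$ to $R$, using $\rho(R)=0$.
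\end{proof}

\begin{rem}
For convex $u$ we have $S_k^+(\n^2u)=S_k(\n^2u)$, and Theorem \ref{thm-comp} is the theorem of Talenti and Tso. For other functions the hypothesis is a condition on $S_k^+$, and it is not implied by $S_k(\n^2u)\le f$. Taking $x=0$ gives the sharp maximum principle $\sup_\Om|u|\le|v(0)|$. The domain enters this bound only through the mean volume of its $(n-k+1)$-dimensional projections.
\end{rem}

\subsection{Sharp Sobolev type inequalities}\

Let $1<p<n-k+1$ and $q=\frac{np}{n-k+1-p}$. By the inequality of Bliss \cite{Bl}, there is a smallest finite constant $C(n,k,p)$ such that
\[
\|\phi\|_{L^q}^p\le C(n,k,p)\,I_{k,p}[\phi]
\]
for all absolutely continuous, radially nondecreasing functions $\phi$ on a ball that vanish on its boundary. This is the constant in the Sobolev inequalities of \cite{Tr2} and \cite[Section 4.2]{DGX} for the Euclidean norm.

\begin{thm}
For every bounded open set $\Om$ and every $u\in\Phi(\Om)$,
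\[
\|u\|^p_{L^q(\Om)}\le C(n,k,p)\,J_{k,p}[u]\le C(n,k,p)\,I^+_{k,p}[u].
\]
The constant is optimal for both functionals.
\end{thm}

\begin{proof}
Apply the radial inequality to $u^*_{k-1}$, and use Proposition \ref{prop-norms} and Theorem \ref{pol}. The constant $C(n,k,p)$ is approached by smooth, compactly supported, radially nondecreasing functions. By scaling, their supports may be placed in any ball contained in $\Om$. For such functions $J_{k,p}=I^+_{k,p}=I_{k,p}$, so the constant cannot be lowered.
\end{proof}

\end{document}
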